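\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}

\newenvironment{rmk}{\begin{trivlist}\item[]{\bf Remark:} }{\end{trivlist}}
\newenvironment{ex}{\begin{trivlist}\item[]{\bf Example:} }{\end{trivlist}}
\newenvironment{prf}{\begin{trivlist}\item[]{\bf Proof:} }{\hfill $\Box$ \end{trivlist}}
\newtheorem{thm}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{prp}[thm]{Proposition}

\newcommand{\lie}[1]{\mathfrak{#1}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Def}{Def}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{{\rm P}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\A}{{\mathcal A}}

\begin{document}
\title{Nahm's equations and the multiplicities of Hitchin fibres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\bf Abstract:} A level set of the classical integrals of Nahm's equations can have many components, most of them non-reduced. We find the multiplicity of each one, for any reductive Lie algebra, and do the same for every fibre of every Hitchin system twisted by a line bundle of degree greater than $\max(0,2g-2)$. The answer is a product of integers attached to the nodes of a Dynkin diagram, which we calculate using arcs on a Kleinian singularity. For the canonical twist the formula holds on all generically regular components, and we determine the remaining multiplicities of the nilpotent cone in rank $3$.

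\section{Introduction}
Nahm's equations for a complex reductive Lie algebra $\lie{g}$ can be written as a single Lax equation
\begin{equation}
\dot\phi=\left[\frac{\phi_0}{z}+\frac{\phi_1}{2},\phi\right],\qquad \phi=\phi_0+\phi_1z+\phi_2z^2,
\label{lax}
\end{equation}
so the invariant polynomials of $\phi$ are conserved. In \cite{H1} Hitchin treated this as a flow on ${\mathcal O}(2)$-twisted Higgs bundles on $\PP^1$, and found that when the spectral curve is a ribbon a certain divisor is conserved as well. The level set of the classical integrals then has in general several components. Each comes with a multiplicity, the number of sheets of a nearby Liouville torus which collapse onto it. This paper calculates these multiplicities, and shows that they are determined by the extra conserved quantities.

The question makes sense for Higgs bundles on any curve, and has been studied mostly for the nilpotent cone with the canonical twist. That cone, with its multiplicities, is the characteristic cycle of the Hecke eigensheaves of Beilinson and Drinfeld \cite{BD}. The component $\phi=0$ was dealt with in \cite{BNR} and the rest of rank $2$ in \cite{H2}. Hausel and Hitchin \cite{HH} gave a formula for any component containing a {\it very stable} Higgs bundle. For $GL(n)$ this covers the generically regular components, where the answer is a product of binomial coefficients, as it is for Hilbert schemes of points on multiple curves \cite{Luan}. The method stops at the other, {\it wobbly}, components. These appear already for $GL(3)$ \cite{HH},\cite{PN}, and for a general group every generically regular component which involves a non-minuscule coweight is wobbly \cite{Gon}. There is recent work on counting components \cite{Ser} and on showing that they are non-reduced \cite{BF}, but we know of no earlier calculation of the multiplicity of a wobbly one.

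Theorem \ref{main} below gives the multiplicity of every component of every fibre, for every reductive group, when the twisting line bundle has degree greater than $\max(0,2g-2)$. For other twists it covers the generically regular components. Each point of the curve where $\phi$ fails to be regular contributes a factor, which depends only on a node of a Dynkin diagram. At a minuscule node the factor is the dimension of a representation of the Langlands dual group, but the others are less familiar. For $G_2$ they are $8$ and $30$, and the trivalent node of $E_8$ gives Chebyshev's ratio $30!/(6!\,10!\,15!)$. We find them by reducing to arcs on a Kleinian singularity $\C^2/\Gamma$, where the triangle inequality in $SU(2)$ shows that the relevant arcs have abelian monodromy and can be written down explicitly.

With the canonical twist there are also components on which $\phi$ is nowhere regular. We do not have a formula for all of these, but in Theorem \ref{three} we calculate them for the nilpotent cone of $GL(3)$, which completes that case.

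\section{Higgs bundles and their defects}
\subsection{Fibres and multiplicities}
Let $C$ be a compact Riemann surface of genus $g$, let $L$ be a line bundle of degree $\ell$, and let $G$ be a connected complex reductive group of rank $r$. A Higgs bundle is a principal $G$-bundle $E$ with a section $\phi\in H^0(C,\ad E\otimes L)$. If $I=(I_1,\dots,I_r)$ are basic invariant polynomials, then $I(\phi)$ lies in $\bigoplus_j H^0(C,L^{\deg I_j})$. The equation $I(\phi)=a$ defines an algebraic stack $\M_a$, the Hitchin fibre.

The {\it multiplicity} of an irreducible component of $\M_a$ is the length of the local ring at its generic point, in any smooth chart. We impose no stability condition. If the component contains stable Higgs bundles whose automorphisms are central, this is also its multiplicity in the fibre of the moduli space. For $C=\PP^1$ and $L={\mathcal O}(2)$, the open set where $E$ is trivial has as a chart the level set $I(\phi)=a$ in the phase space $\lie{g}^3$ of Nahm's equations.

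An element of $\lie{g}$ is regular if its centralizer has dimension $r$. A point of $C$ at which $\phi$ is not regular will be called a {\it defect}, and $\phi$ is {\it generically regular} if there are finitely many. We use Kostant's results \cite{Kos}: the map $I:\lie{g}\rightarrow\C^r$ is flat with reduced normal fibres, and at a regular element $\phi$ it is a submersion with $\ker dI=\im\ad\phi$.

\subsection{Simple defects}
Fix $a$. There is a set $C^0\subset C$ with finite complement on which $a$ lifts locally to a holomorphic map $\sigma(t)$ into a Cartan subalgebra, such that each root vanishes on $\sigma$ either identically or nowhere. The roots which vanish are those of a Levi subgroup $H$, determined by $a$ up to conjugacy. For the nilpotent cone $a=0$ we have $H=G$.

Let ${\mathcal N}$ be the variety of nilpotent elements of $\lie{h}$. The Jordan decomposition identifies $I^{-1}(a(t))$ with $G\times_H(\sigma(t)+{\mathcal N})$ for each $t$, and by flatness this is an isomorphism of families. So near a point of $C^0$ we may write $\phi=\sigma+\psi$, where $\psi(t)$ takes values in ${\mathcal N}$ and is defined up to an $H$-valued gauge transformation. The same holds for deformations of $\phi$ in $\M_a$.

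If $\phi$ is generically regular, then $\psi(t)$ lies in a unique Borel subalgebra for small $t\ne0$, and this extends over $t=0$. After a gauge transformation $\psi$ therefore takes values in the nilradical $\lie{n}$ of a fixed Borel subalgebra. Let $\psi_i$ be its components in the simple root spaces. The defects are the zeros of $\prod\psi_i$.

\begin{definition} A defect at $t=0$ is simple, of type $i$, if it lies in $C^0$, the function $\psi_i$ has a simple zero, the other $\psi_j$ do not vanish, and $\psi(0)$ is a subregular nilpotent of $\lie{h}$.
\end{definition}

Here $i$ is a node of the Dynkin diagram of $H$. We attach to it an integer $m_i$, according to the simple factor of $\lie{h}$ containing it, by the following table. The nodes are in Bourbaki's order, and $\beta(n,k)=\sum_{j\ge0}(j+1)\binom{2n}{k-2j}$.
$$\begin{array}{c|l}
A_{n-1}& m_k=\binom{n}{k}\\[3pt]
B_n& m_k=\binom{2n}{k}\\[3pt]
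C_n& m_k=\beta(n+1,k)\ \ (k\le n-1),\qquad m_n=2^n\\[3pt]
D_n& m_k=\beta(n,k)\ \ (k\le n-2),\qquad m_{n-1}=m_n=2^{n-1}\\[3pt]
G_2& 30,\ 8\\[3pt]
F_4& 27,\ 405,\ 4620,\ 80\\[3pt]
E_6& 27,\ 80,\ 405,\ 4620,\ 405,\ 27\\[3pt]
E_7& 135,\ 1024,\ 12393,\ 1021020,\ 45632,\ 1808,\ 56\\[3pt]
E_8& 4374,\ 229376,\ 17773749,\ 77636318760,\ 642796875,\ 5206250,\ 39375,\ 250
\end{array}$$

\begin{thm}\label{main} Let $Z$ be an irreducible component of $\M_a$. Suppose either that $\ell>\max(0,2g-2)$ or that $Z$ contains a generically regular Higgs bundle. Then the general point of $Z$ has finitely many defects, all simple. If their types are $i_1,\dots,i_n$, the multiplicity of $Z$ is
$$m_{i_1}m_{i_2}\cdots m_{i_n}.$$
\end{thm}

The proof occupies the next two sections.

\begin{rmk} The right hand side of (\ref{lax}) is also equal to $[-\phi_1/2-z\phi_2,\phi]$. So near any point of $\PP^1$ the Nahm flow acts by holomorphic gauge transformations, and the positions and types of the defects are conserved. For a ribbon in $GL(2m)$ we have $H=GL(2)^m$, the defects of a general point correspond to the points of the divisor $D$ of \cite{H1}, and the multiplicity is $2^{\deg D}$.
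\end{rmk}

\begin{ex} For Nahm's equations with $\lie{g}=\lie{sl}(2,\C)$, the condition $\det\phi=0$ defines an intersection of five quadrics in $\PP^8$. One component consists of the squares of $\C^2$-valued linear polynomials. It has no defects and is a copy of $\PP^3$ of degree $8$. The other consists of a quadratic polynomial times a constant nilpotent. It has two defects and is a copy of $\PP^2\times\PP^1$ of degree $6$. The theorem gives $8+2^2\cdot6=2^5$, in agreement with B\'ezout.
\end{ex}

\section{From the curve to the disc}
\subsection{Local deformations}
Let $(E,\phi)\in\M_a$ be generically regular. For $z\in C$ let $\Def_z$ be the functor, on Artin local rings, of deformations of the germ of $\phi$ at $z$ with $I(\phi)=a$, modulo gauge transformations. Its tangent space is the stalk of $\ker dI/\im\ad\phi$, which has finite length. By Schlessinger's criteria it has a hull $R_z$, and $R_z=\C$ unless $z$ is a defect. The following is an infinitesimal relative of Ng\^o's product formula \cite{Ngo}.

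\begin{prp}\label{product} The map from deformations of $(E,\phi)$ in $\M_a$ to $\prod_z\Def_z$ is formally smooth.
\end{prp}
\begin{prf} Let $\Lambda'\rightarrow\Lambda$ be a surjection of Artin rings with one-dimensional kernel. Suppose we have a global deformation over $\Lambda$, and a lift to $\Lambda'$ near each defect. Near any other point a lift exists because $dI$ is surjective, and any two are isomorphic because $\ker dI=\im\ad\phi$. The automorphisms of a lift which are trivial over $\Lambda$ form the coherent sheaf $\ker\ad\phi$. So the obstruction to gluing the local lifts lies in $H^2(C,\ker\ad\phi)=0$.
\end{prf}

It follows that the completed local ring of a chart of $\M_a$ is a power series ring over the completed tensor product of the $R_z$. In particular, if each $R_z$ has a single minimal prime, then just one component passes through $(E,\phi)$, and its multiplicity is the product of the lengths of the $R_z$ at those primes.

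\subsection{The general point of a component}
We show first that no defect is fixed. The dimension count follows the lines of \cite{BD} for $L=K$ and \cite{CL} for $GL(n)$.

\begin{prp}\label{move} Let $Z$ be as in Theorem \ref{main} and let $z\in C$. Then the general point of $Z$ has no defect at $z$.
\end{prp}
\begin{prf} Suppose first that $\ell>\max(0,2g-2)$. The stack of all Higgs bundles has dimension at least $\chi(\ad E\otimes L)-\chi(\ad E)=\ell\dim G$ at each point, and the space of all $a$ has dimension $\frac{\ell}{2}(\dim G+r)-r(g-1)$. Hence
$$\dim Z\ge d_0=\frac{\ell}{2}(\dim G-r)+r(g-1).$$
It is enough to show that the closed substack ${\mathcal I}_z$, where $z$ is a defect, meets each fibre in dimension less than $d_0$. Scaling $\phi$ to zero preserves ${\mathcal I}_z$, so by semicontinuity of fibre dimension we may take $a=0$.

A nilpotent $\phi$ lies generically in one orbit $O$, with Jacobson--Morozov grading $\lie{g}=\bigoplus\lie{g}_j$. It determines a reduction of $E$ to the parabolic subgroup with Lie algebra $\lie{g}_{\ge0}$. Writing the same symbols for the associated bundles, $\phi$ is a section of $\lie{g}_{\ge2}\otimes L$. The deformations of such data are governed by the complex
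\begin{equation}
\ad\phi:\lie{g}_{\ge0}\rightarrow\lie{g}_{\ge2}\otimes L.
\label{complex}
\end{equation}
Its cokernel is torsion, so its second hypercohomology vanishes and we have a smooth stratum of dimension
$$\chi(\lie{g}_{\ge2}\otimes L)-\chi(\lie{g}_{\ge0})=\ell\dim\lie{g}_{\ge2}+(g-1)(\dim\lie{g}_0+\dim\lie{g}_1)-\deg\lie{g}_1.$$
Now $\ad\phi$ induces a generic isomorphism from $\lie{g}_{-1}=\lie{g}_1^*$ to $\lie{g}_1\otimes L$, so $-\deg\lie{g}_1\le\frac{\ell}{2}\dim\lie{g}_1$. Since $\dim O=2\dim\lie{g}_{\ge2}+\dim\lie{g}_1$, the dimension of the stratum is at most
\begin{equation}
\frac{\ell}{2}\dim O+(g-1)(\dim G-\dim O),
\label{bound}
\end{equation}
with equality if and only if that map is an isomorphism everywhere. The number (\ref{bound}) equals $d_0$ for the regular orbit and is smaller for the others.

For the regular orbit the defects are the points of the divisors $D_i$ of the simple root components of $\phi$. The first hypercohomology of (\ref{complex}) maps onto the sections of the cokernel, and these map onto $\bigoplus_iH^0({\mathcal O}_{D_i}(D_i))$. So the map from the stratum to the product of symmetric powers of $C$ is a submersion, and ${\mathcal I}_z$ has positive codimension in the stratum. This proves the first case.

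Now let $L$ be arbitrary and suppose that $Z\subset{\mathcal I}_z$. Take a generically regular point $(E,\phi)$ of $Z$ lying on no other component. By Proposition \ref{product} the ideal of ${\mathcal I}_z$ in $R_z$ is nilpotent. Multiply $\phi$ by a section of a line bundle of large degree which does not vanish at $z$. This changes neither $R_z$ nor the ideal, so by Proposition \ref{product} again a whole component of the new fibre lies in ${\mathcal I}_z$, contradicting the first case.
\end{prf}

So the general point of $Z$ is generically regular, with all its defects in $C^0$.

\begin{prp}\label{simple} The defects of the general point of $Z$ are simple.
\end{prp}
\begin{prf} Work in a chart and give $Z$ its reduced structure. A general point lies on no other component. Near it the reduced locus of defects in $Z\times C$ is \'etale over $Z$, and the dimension of the centralizer of $\phi$ is constant on each sheet. By Proposition \ref{product}, any deformation over $\C[[\lambda]]$ of the germ $\psi$ at a defect is induced by a formal curve in $Z$. In such a deformation, then, the defect can neither split nor change its centralizer dimension.

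Apply this to $\psi+\lambda\psi'$ with $\psi'\in\lie{n}$ a general constant. The locus of defects is the union of the curves $\psi_i(t)+\lambda\psi_i'=0$. Those through the origin are smooth and distinct, of total degree $\sum_i\ord\psi_i$ over the $\lambda$-line. Hence just one $\psi_i$ vanishes, and it has a simple zero. Now take $\psi'$ general subject to $\psi_i'=0$. This hyperplane in $\lie{n}$ is the nilradical of a minimal parabolic subalgebra, and its general element is subregular. Therefore $\psi(0)$ is subregular.
\end{prf}

It remains to show that for a simple defect of type $i$ the ring $R_z$ has a single minimal prime, at which its length is $m_i$.

\section{Arcs on a Kleinian singularity}
\subsection{A finite-dimensional model}
We use the theorem of Brieskorn and Slodowy \cite{Slo}. The transverse slice $X\subset{\mathcal N}$ at a subregular element is a Kleinian singularity
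$$X=\C^2/\Gamma=\{f(x_1,x_2,x_3)=0\},\qquad\Gamma\subset SU(2).$$
The map $H\times X\rightarrow{\mathcal N}$ is smooth, and the Springer resolution restricts to the minimal resolution of $X$. If the simple factor in question has type $A$, $D$ or $E$, then $X$ has the same type and its exceptional curves correspond to the simple roots. For $B_n,C_n,F_4,G_2$ it has type $A_{2n-1},D_{n+1},E_6,D_4$. A short simple root then corresponds to a curve fixed by the symmetry of the diagram, and a long one to a nontrivial orbit of curves. These four rows of the table are obtained from the others by this rule.

Since $\psi_i=0$ is the equation of the exceptional divisor of type $i$, a simple defect is gauge equivalent to an arc in $X$ whose lift meets one exceptional curve transversally, at a point lying on no other. We call this a {\it simple arc}.

Let $\A$ be the Banach algebra of functions continuous on $|t|\le1$ and holomorphic inside, and write $f_3=\partial f/\partial x_3$. Let $\gamma=(\gamma_1,\gamma_2,\gamma_3)$ be a nonconstant germ of an arc through the singular point. After renumbering the coordinates and rescaling $t$, we have $\gamma\in\A^3$ and $f_3(\gamma)=t^c\cdot{\rm unit}$. For a large integer $N$ let $Y$ be the germ at $\gamma$ of
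$$\{x\in\A^3:\ f(x)=0,\ \ x_1-\gamma_1\mbox{ and }x_2-\gamma_2\mbox{ are polynomials of degree}<N\}.$$
By the implicit function theorem, the vanishing of the terms of $f(x)$ of degree $\ge c$ determines $x_3$ in terms of $x_1,x_2$. So $Y$ is defined in $\C^{2N}$ by $c$ holomorphic equations, the first $c$ coefficients of $f(x)$. This is a variant of Drinfeld's model for the neighbourhood of an arc \cite{Dr}.

\begin{prp}\label{model} For large $N$, at each point of $Y$ near $\gamma$, the map from $Y$ to the product of the functors $\Def_z$ over the defects is formally smooth.
\end{prp}
\begin{prf} On the affine open set $f_3\ne0$ of $X$, the functions $x_1,x_2$ are local coordinates. This set lies in the regular orbit, so $\partial/\partial x_j=[\xi_j(x),x]$ for regular $\lie{h}$-valued functions $\xi_1,\xi_2$. Choose $M\ge1$ so that $f_3^M\xi_j$ is regular on $X$, and take $N\ge Mc$.

Along an arc near $\gamma$ the function $f_3$ has $c$ zeros, which include the defects. Let $\Lambda'\rightarrow\Lambda$ have kernel $\C\varepsilon$. Suppose given a deformation of the arc in $Y$ over $\Lambda$, and a lift to $\Lambda'$ of its class in $\Def_z$ at each of these zeros $z$. Since $H\times X\rightarrow{\mathcal N}$ is smooth, the local lifts are represented by germs of arcs in $X$ extending the given deformation.

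Take any lift $\tilde x$ over $\Lambda'$ which satisfies the polynomial conditions. The local lifts are $\tilde x+\varepsilon\eta_z$, and $f(\tilde x)=\varepsilon o$ where $o=-df(\eta_z)$ near $z$. Choose polynomials $\eta_1,\eta_2$ of degree $<N$ agreeing modulo $f_3^M$ with the first two components of each $\eta_z$. The equation $df(\eta)=-o$ then has a solution $\eta_3\in\A$, so $\tilde x+\varepsilon\eta$ is a lift in $Y$. The difference $\eta-\eta_z$ is a holomorphic combination of the $f_3^M\partial/\partial x_j$, and hence is an infinitesimal gauge transformation.
\end{prf}

The same proof applies to the total space of the $Y$'s when $\gamma$ depends on a parameter.

\subsection{Monodromy}
Assume that $X$ has type $D$ or $E$; we return to type $A$ in Section \ref{numbers}. The group $\Gamma/\{\pm1\}$ has three special orbits on $\PP^1$, corresponding to the three arms of the diagram. Fix one, with stabilizer of order $p$. Choose unitary coordinates $(u,v)$ on $\C^2$ so that the line $v=0$ belongs to it. The diagonal elements of $\Gamma$ then form a cyclic group of order $2p$.

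Blowing up the origin of $\C^2$ and dividing by $\Gamma$ produces the central exceptional curve. At the chosen special point there is an $A_{p-1}$ singularity with coordinates $u^{2p},uv,(v/u)^p$, whose resolution gives the arm. Number its curves $k=1,\dots,p-1$ from the free end, and let $k=p$ be the central curve. The simple arcs of type $k$ are then
\begin{equation}
u=t^{k/2p}e(t),\qquad v=t^{1-k/2p}s(t),\qquad e(0)\ne0,
\label{shape}
\end{equation}
where $e,s$ are holomorphic, $s(0)\ne0$ if $1<k<p$, and $[e(0):s(0)]$ is not special if $k=p$.

We shall also need a {\it homogeneous arc} of each type. For $k<p$ this is $e=1$, $s=0$, which is not simple unless $k=1$. For $k=p$ it is a simple arc with $e$ and $s$ constant.

\begin{prp}\label{mono} Let $\gamma$ be a simple or homogeneous arc of type $k$, on a sufficiently small disc. Every arc close to $\gamma$ has the form
\begin{equation}
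u=e\prod_jq_j^{\,j/2p},\qquad v=s\prod_jq_j^{\,1-j/2p},
\label{param}
\end{equation}
where $e,s\in\A$ and the $q_j$ are monic polynomials of degrees $d_j$ with $\sum jd_j=k$. If $\gamma$ is simple then $\sum d_j=1$.
\end{prp}
\begin{prf} Put $\theta=k/2p\le1/2$. A nearby arc meets the singular point at $t_1,\dots,t_n$, close to $0$, and lifts elsewhere to a multivalued map $(u,v)$. Choose loops around the $t_j$ whose product is the boundary circle. Let $g_j\in\Gamma$ be their monodromies, with eigenvalues $e^{\pm2\pi i\theta_j}$, $0\le\theta_j\le1/2$.

The function $\frac12\log(|u|^2+|v|^2)$ is single-valued and subharmonic. Near $t_j$ it is $\nu_j\log|t-t_j|+O(1)$, where $\nu_j>0$ and $\nu_j\equiv\pm\theta_j$ modulo $\Z$. So $\nu_j\ge\theta_j$. For $\gamma$ itself the mass of the Laplacian on a small disc, divided by $2\pi$, is as close as we like to $\theta$. This mass is a boundary integral, so the same is true for nearby arcs. Since $\theta$ and the $\nu_j$ are multiples of $1/|\Gamma|$, we obtain
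$$\sum\theta_j\le\sum\nu_j\le\theta.$$

On the other hand $g_1\cdots g_n$ is the monodromy of $\gamma$, at distance $2\pi\theta$ from the identity in the unit sphere $SU(2)$. The triangle inequality gives $\sum\theta_j\ge\theta$. So equality holds throughout, each $\theta_j$ is positive, and the points $1,g_1,g_1g_2,\dots$ lie in order on a minimal geodesic.

If $k<p$ this geodesic is unique and consists of diagonal matrices. Hence $g_j$ multiplies $u$ by $e^{2\pi i\theta_j}$ and $v$ by its inverse, and $2p\theta_j$ is an integer. The quotients $u/\prod(t-t_j)^{\theta_j}$ and $v/\prod(t-t_j)^{1-\theta_j}$ are single-valued with removable singularities, which is (\ref{param}). If $k=1$ then $n=1$. If $\gamma$ is simple and $k>1$, then $uv$ has just one zero along $\gamma$, and so along the nearby arc, and again $n=1$.

If $k=p$ and $n\ge2$, the $g_j$ are non-central and are diagonal in common coordinates $(u',v')$, whose axes are therefore special. Then $u'v'$ is single-valued with at least two zeros. But there are finitely many possibilities for the axes, and for each of them $u'v'$ has only a simple zero along $\gamma$. So $n=1$ and $g_1=-1$, which gives (\ref{param}).
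\end{prf}

Conversely (\ref{param}) always defines an arc, since the $x_a$ are polynomials in $u^{2p},uv,v^{2p}$. As the arc tends to $\gamma$ the roots of the $q_j$ tend to zero and, by the maximum principle, $e$ and $s$ tend to their values for $\gamma$. For each $d=(d_j)$ allowed by the proposition, let $Y_d$ be the germ, at this limiting point, of the set of $(q,e,s)$ whose arc lies in $Y$.

The derivative of $(x_1,x_2)$ with respect to $(e,s)$ is multiplication by a $2\times2$ matrix whose determinant vanishes only at $t=0$. For large $N$ its image contains $t^N\A^2$. So $Y_d$ is a finite-dimensional manifold, and its projection to the space of polynomials $q_j$ is a submersion. The map $\pi_d:Y_d\rightarrow Y$ is finite, since $\gamma$ has just one preimage. It is injective where the roots are distinct, since they and their types can be read off from the arc. By Proposition \ref{mono} the images of the $\pi_d$ cover $Y$.

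\begin{prp}\label{const} For a simple arc the ring $R_z$ has a single minimal prime, and its length there depends only on the type of the arc.
\end{prp}
\begin{prf} There is only one $Y_d$, so $Y$ is irreducible, and by Proposition \ref{model} so is the spectrum of $R_z$. Given a holomorphic family of simple arcs, the total space of the corresponding $Y$'s is formally smooth over $R_z$ at each member of the family. It is thus irreducible there, and its multiplicity is locally constant along the family. Any two simple arcs of the same type are joined by such a family: interpolate $(e,s)$ linearly, omitting finitely many values of the complex parameter.
\end{prf}

For the moment let $m_k$ denote this length for the $k$th curve of our arm. We have to show that it is the number in the table.

\subsection{The circle action}
Let $x_a$ have degree $2w_a$ in $(u,v)$, so that $f$ is weighted homogeneous of degree $h=w_1+w_2+w_3-1$, the Coxeter number. Up to order the weights are as follows.
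$$\begin{array}{c|c|c|c|c}
 &D_n&E_6&E_7&E_8\\ \hline
w_a&2,\,n-2,\,n-1&3,\,4,\,6&4,\,6,\,9&6,\,10,\,15\\
h&2n-2&12&18&30\\
p&2,\,2,\,n-2&2,\,3,\,3&2,\,3,\,4&2,\,3,\,5
\end{array}$$
For a positive rational number $y$, let $y!$ be the product of the positive terms of the sequence $y,y-1,y-2,\dots$, and put
$$B(\kappa)=\frac{(\kappa h)!}{(\kappa w_1)!\,(\kappa w_2)!\,(\kappa w_3)!}.$$

\begin{prp}\label{rec} Let $1\le k\le p$ and $\kappa=k/p$. Then
\begin{equation}
B(\kappa)=\sum_{d_1+2d_2+\dots=k}(\kappa-1)(\kappa-2)\cdots(\kappa-|d|+1)\prod_j\frac{m_j^{d_j}}{d_j!}
\label{recursion}
\end{equation}
where $|d|=\sum d_j$. Equivalently, $\kappa B(\kappa)$ is the coefficient of $y^k$ in $(1+m_1y+m_2y^2+\dots)^\kappa$.
\end{prp}
\begin{prf} Let $\gamma$ be the homogeneous arc of type $k$. It is fixed by the action $x_a(t)\mapsto\tau^{\kappa w_a}x_a(t/\tau)$ of a finite cover of the circle. This action is linear on $\C^{2N}$ and preserves $Y$. An invariant analytic cycle of codimension $c$ in a ball has a class in the equivariant cohomology of degree $2c$, which we regard as a rational number. We calculate the class of $Y$ in two ways.

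The coefficient of $t^l$ in $x_a$ has weight $\kappa w_a-l$. The maps $\pi_d$ are equivariant if the coefficients of $q_j$ have weights $1,\dots,d_j$, and the coefficients of $t^l$ in $e$ and $s$ have weights $-l$ and $\kappa-|d|-l$.

The numbers $\kappa w_1,\kappa w_2$ are congruent modulo $\Z$ to $0,\kappa$ in some order. This is clear if $k=p$. If $k<p$, then $x_1,x_2$ are local coordinates along $v=0$, so one contains the monomial $u^{2w_a}$ and the other the monomial $u^{2w_a-1}v$. Invariance then gives $w_a\equiv0$ and $w_a\equiv1$ modulo $p$ respectively. So the weights $\le0$ among all the coefficients of $x_1,x_2$ are $-l$ and $\kappa-1-l$, for $l\ge0$.

Since $Y_d$ is cut out transversally by the coefficients of $x_1,x_2$ of degree $\ge N$, the virtual representation $\C^{2N}-TY_d$ consists of all the coefficients of $x_1,x_2$ minus those of $q,e,s$. After cancellation there remain the positive weights of $x_1,x_2$ and the weights $\kappa-1,\dots,\kappa-|d|+1$, minus the weights of the $q_j$. Its dimension is
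$$\lceil\kappa w_1\rceil+\lceil\kappa w_2\rceil-1=\kappa(w_1+w_2-1)=\kappa(h-w_3)=c.$$
So the images of the $\pi_d$, which are distinct, are the components of $Y$, and all have codimension $c$. The fixed locus in $Y_d$ is obtained by varying the constant $e$ (and also the constant $s$ if $k=p$), and it maps isomorphically to the fixed locus in $\C^{2N}$. The localization formula \cite{AB} therefore gives the class of $\pi_d(Y_d)$ as
$$(\kappa w_1)!\,(\kappa w_2)!\ \frac{(\kappa-1)\cdots(\kappa-|d|+1)}{\prod_jd_j!}.$$

At a general point of $Y_d$ the roots of the $q_j$ are distinct. Moreover $s$ does not vanish at them, because for large $N$ the tangent space of $Y_d$ contains the direction which adds a constant to $s$. So the defects are simple, with $d_j$ of type $j$. By Propositions \ref{model} and \ref{const} the component has multiplicity $\prod m_j^{d_j}$ in $Y$.

Finally, $Y$ has codimension $c$ and is defined by $c$ equations, of weights $\kappa h-l$ for $0\le l<c$. Its class is the product $(\kappa h)!/(\kappa w_3)!$ of these weights. Equating the two expressions gives (\ref{recursion}). When $k=p$ only the component with $|d|=1$ is present, but then the other terms of (\ref{recursion}) are zero.
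\end{prf}

\subsection{The numbers}\label{numbers}
The term with $|d|=1$ in (\ref{recursion}) is $m_k$, so the equation determines $m_1,m_2,\dots$ in turn. The end of an arm gives $B(1/p)$ and the trivalent node gives $h!/(w_1!\,w_2!\,w_3!)$.

For the exceptional types the values needed, apart from $B(1)$, are
$$\begin{array}{c|l}
E_6&B(\frac12)=80,\quad B(\frac13)=27,\quad B(\frac23)=\frac{567}{2}\\[5pt]
E_7&B(\frac12)=1024,\quad B(\frac13)=135,\quad B(\frac23)=\frac{18711}{2},\quad B(\frac14)=56,\quad B(\frac34)=\frac{88400}{3}\\[5pt]
E_8&B(\frac12)=229376,\quad B(\frac13)=4374,\quad B(\frac23)=14585103,\\[5pt]
 &B(\frac15)=250,\quad B(\frac25)=20625,\quad B(\frac35)=\frac{8181250}{3},\quad B(\frac45)=\frac{873640625}{2}
\end{array}$$
and substitution gives the entries in the table. For instance, on the long arm of $E_8$ the equation for $k=2$ is $20625=m_2-\frac35\cdot\frac12\cdot250^2$, so $m_2=39375$.

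For $D_n$ the short arms give $B(1/2)=2^{n-1}$. On the long arm $p=n-2$ and
$$\kappa B(\kappa)=\frac{\kappa\,(2k+2\kappa)!}{(2\kappa)!\,k!\,(k+\kappa)!}=\frac{4^k}{k!}\Big(\kappa+\frac12\Big)\Big(\kappa+\frac32\Big)\cdots\Big(\kappa+k-\frac12\Big).$$
This is the coefficient of $\zeta^k$ in $(1-4\zeta)^{-\kappa-1/2}$. Writing it as a residue and substituting $\zeta=y/(1+y)^2$, it becomes the coefficient of $y^k$ in
$$(1+y)^{2k}\left(\frac{1+y}{1-y}\right)^{2\kappa}=\left(\frac{(1+y)^{2n}}{(1-y^2)^2}\right)^{\kappa}.$$
Hence $m_k$ is the coefficient of $y^k$ in $(1+y)^{2n}(1-y^2)^{-2}$, which is $\beta(n,k)$.

There remains type $A_{n-1}$, where $f=x_1x_3-x_2^n$. A simple arc of type $k$ has $x_1=t^ke$ and $x_2=ts$, with $e,s$ units. Along a nearby arc $x_2$ has a single zero $t_1$, so $x_1=(t-t_1)^ke$ and $x_2=(t-t_1)s$. This replaces (\ref{param}), and Proposition \ref{const} follows as before. The simple arc $e=s=1$ is fixed by the circle action in which $x_1,x_2,x_3$ have weights $k,1,n-k$. Here $c=k$, the class of $Y$ is $n!/(n-k)!$, and the class of the reduced space is $k!$. So $m_k=\binom{n}{k}$.

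Together with Propositions \ref{product}, \ref{move} and \ref{simple}, this completes the proof of Theorem \ref{main}.

\begin{rmk} The fundamental coweight at a node defines a representation of the Langlands dual Lie algebra. At a minuscule node $m_i$ is its dimension, in line with the mirror symmetry picture of \cite{HH}. At every other node $m_i$ is larger. For the adjoint representations of $D_n$ ($n\ge4$), $E_6$, $E_7$ and $E_8$ the excess is $2$.
\end{rmk}

\section{The canonical twist in rank 3}
\subsection{Components}
Now let $L=K$ and $g\ge2$. The bound (\ref{bound}) is then independent of the orbit, and the nilpotent cone is Lagrangian \cite{Lau}. For $GL(3)$, regarding $E$ as a vector bundle, there are three kinds of component. The component $\phi=0$ has multiplicity $2^{3g-3}3^{5g-5}$ \cite{BNR}. A generically regular component with $n$ defects has multiplicity $3^n$.

On the others $\phi$ has rank one. There are then subbundles $A\subset\ker\phi\subset E$ of ranks $1$ and $2$, and $\phi$ is given by a map $E/\ker\phi\rightarrow AK$. By the case of equality in (\ref{bound}), we have a component precisely when this map is an isomorphism. Put $Q=\ker\phi/A$. For given degrees of $A$ and $Q$ the stratum is smooth and retracts onto the split bundles, so it is irreducible. Define
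$$\delta=\deg Q-\deg A-(g-1).$$
Passing to the dual Higgs bundle changes the sign of $\delta$.

\begin{thm}\label{three} Put $\varphi(0)=2$, and $\varphi(l)=3\cdot2^{|l|-1}$ for $l\ne0$. A component of the nilpotent cone of $GL(3)$ on which $\phi$ has rank one, with invariant $\delta$, has multiplicity
$$3^g\sum_{|l|\le2g-3}\binom{4g-6}{2g-3+l}\varphi(l-\delta).$$
\end{thm}

For $|\delta|\ge2g-2$ this is $2^{|\delta|-2g+2}\,3^{5g-5}$, the virtual multiplicity of \cite{HH}. For smaller $|\delta|$ that number is not an integer, and the component is wobbly.

\begin{ex} In genus $2$ the multiplicities for $|\delta|=0,1,2$ are $90$, $126$ and $243$.
\end{ex}

\subsection{Weights}
We fix $\det E$ and take $\phi$ trace-free, which only removes a smooth factor. Consider the split Higgs bundle $A\oplus Q\oplus AK$, where $R=QA^{-1}K$ is a general line bundle of its degree, and put $R'=K^3R^{-1}$. Then
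$$\nu=\chi(R)=2g-2+\delta,\qquad\nu'=\chi(R')=2g-2-\delta.$$
By duality we may assume that $\nu'>0$, so that $H^1(R')=0$.

For each real $\epsilon$ this point is fixed by scaling $\phi$ with weight $1$ and acting on $A,Q,AK$ with weights $0,\epsilon,1$. These actions generate a two-dimensional torus. The cokernel of $\ad\phi$ is $K\oplus K^2\oplus R\oplus R'$, and the kernel is its Serre dual. So the space ${\mathbf H}^1$ of first order deformations is the sum of the following pieces.
$$\begin{array}{l|c||l|c}
 &\mbox{weight}& &\mbox{weight}\\ \hline
\omega\in H^0(K)&1&e\in H^1({\mathcal O})&0\\
x\in H^0(R)&1+\epsilon&u\in H^1(KR^{-1})&-\epsilon\\
y\in H^0(R')&2-\epsilon&v\in H^1(KR'^{-1})&\epsilon-1\\
q\in H^0(K^2)&2&b\in H^1(K^{-1})&-1
\end{array}$$
The obstruction space is ${\mathbf H}^2=H^1(K)\oplus H^1(R)$, with weights $1$ and $1+\epsilon$.

Kuranishi's construction embeds a neighbourhood of $0\in{\mathbf H}^1$ equivariantly in the affine space of pairs $(\bar\partial,\phi)$. It gives an equivariant map $\Psi$ to ${\mathbf H}^2$ whose zero scheme is a versal family. The symplectic form on pairs pulls back to a form $\Omega$ of weight $1$, which is the Serre pairing at the origin. The coefficients $a_2,a_3$ of the characteristic polynomial, projected to $H^0(K^2)$ and $H^0(K^3)$, are holomorphic maps of weights $2$ and $3$. The nilpotent cone is $\Psi=a_2=a_3=0$.

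It contains the subspace $V$ with coordinates $(e,u,v,b)$, because for $0\le\epsilon\le1$ these have weights $\le0$. Taking $\epsilon=1/2$, we see that over $V$ the operator $\bar\partial$ preserves the flag $A\subset A\oplus Q$ and $\phi$ is still an isomorphism from the last quotient to $AK$. A count of dimensions shows that $V$ is our component. Its multiplicity is therefore the length at the origin of the scheme $\Psi=a_2=a_3=0$ in the variables $(\omega,x,y,q)$, for a fixed general small value of $(e,u,v,b)$.

The next proposition adapts Laumon's argument \cite{Lau} for the existence of very stable bundles.

\begin{prp}\label{weight} Let $0\le\epsilon\le1$. Consider a point of the nilpotent cone whose coordinates of negative weight vanish and whose coordinates of weight $0$ are general. Then its coordinates of weight $1$ vanish.
\end{prp}
\begin{prf} Restrict to the subspace where the coordinates of negative weight vanish. Let $z^0,z^1$ be the coordinates of weights $0,1$, and let $\xi$ be the vector field generating the action. All the other weights exceed $1$, so $i_\xi\Omega=\sum\alpha_{ij}(z^0)z^1_i\,dz^0_j$ with $(\alpha_{ij})$ invertible. The nilpotent locus is isotropic and invariant, so this $1$-form vanishes on each stratum of an invariant stratification. By Sard's theorem the projection of each stratum to the $z^0$-space is a submersion over a general point, and there $z^1=0$.
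\end{prf}

Note that only three cases arise here: $\epsilon=0$, $\epsilon=1$ and $0<\epsilon<1$.

\subsection{The multiplicity}
We now prove Theorem \ref{three}. A monomial in $(\omega,x,y,q)$ can occur in an equation of weight $w$ only if its own weight is at least $w$ for every $\epsilon\in[0,1]$. In particular the part of $a_2$ which is linear in these variables involves $q$ alone. Up to sign it is the identity at the origin, so it is invertible.

Suppose first that $\nu\le0$. Then $x$ and $u$ are absent and $\dim H^1(R)=-\nu$. Take $\epsilon=1$. The terms of lowest weight in our equations are their restrictions to $b=0$. By Proposition \ref{weight} a common zero of these has $\omega=y=0$, and then $a_2=0$ gives $q=0$. There are as many equations as variables, so the length is the product of the weights of the equations divided by that of the variables:
$$2^{-\nu}\cdot2^{3g-3}\cdot3^{5g-5}/2^{3g-3}=2^{-\nu}3^{5g-5}.$$
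This agrees with the theorem.

Now suppose that $\nu>0$, so that $\Psi$ is a single function. Solve $a_2=0$ for $q$. The solution has weight $2$ and lies in $\lie{m}^2$, where $\lie{m}=(\omega,x,y)$. The part of $\Psi$ linear in $(\omega,x,y)$ does not involve $\omega$: the coefficient could depend only on $e$, and deformations which preserve the splitting into $Q$ and $A\oplus AK$ are unobstructed. The quadratic term of $\Psi$ at the origin is the moment map $\langle u,x\rangle-\langle v,y\rangle$ for the automorphisms. So for general $u,v$, in suitable bases,
$$\Psi\equiv x_1-y_1\quad\mbox{modulo }\lie{m}^2.$$
Thus $\Psi=a_2=0$ defines a smooth germ $\Sigma$ of dimension $5g-5$, and we want the colength of the ideal generated by the $5g-5$ components of $a_3$.

By the weights, the only monomials of degree $\le2$ in $a_3$ are the $x_iy_j$. The bilinear map so defined depends only on $e$, and at $e=0$ it is, up to sign, multiplication $H^0(R)\times H^0(R')\rightarrow H^0(K^3)$. Hence it is non-zero whenever $x$ and $y$ are. The components of $a_3$ lie in the ideal
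$$J=(x_iy_j)+\lie{m}^3$$
and we claim that $J$ is integral over the ideal they generate.

By the valuative criterion we must show that $\ord a_3=\ord J$ along any germ of a curve in $\Sigma$. Normalize the order so that $\ord\lie{m}=1$. If $\ord x+\ord y<3$, the bilinear term dominates and the claim holds. Otherwise $\ord J=3$, and we can choose $\epsilon\in[0,1]$ with $\ord x\ge1+\epsilon$ and $\ord y\ge2-\epsilon$. Each of $\omega,x,y,q$ then has order at least its weight. Form the point whose coordinates of positive weight are the coefficients of exactly that order, whose coordinates of weight $0$ have their fixed values, and whose coordinates of negative weight are zero. At this point $\Psi=a_2=0$, and $a_3$ is the coefficient of order $3$ of $a_3$ along the curve. One of $\omega,x,y$ has order $1$, and so has weight $1$. Proposition \ref{weight} then shows that $a_3\ne0$ at the point. This proves the claim.

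The colength we want is therefore the Hilbert--Samuel multiplicity $e(J)$. Write $M=4g-5$. Using $\omega,x,y_2,y_3,\dots$ as coordinates on $\Sigma$, the ideal $J$ is integral over $J_0+(\omega_1^3,\dots,\omega_g^3)$, so $e(J)=3^ge(J_0)$. Here $J_0$ is an ideal in $M$ variables, generated by all cubics and by the quadrics vanishing on two disjoint linear subspaces $\PP^{\nu-2},\PP^{\nu'-2}\subset\PP^{M-1}$.

Blowing up the origin and then these two subspaces makes $J_0$ invertible. After the first blow-up the normal bundle of $\PP^{\nu-2}$ is ${\mathcal O}(1)^{\nu'}\oplus{\mathcal O}(-1)$. The self-intersection formula for the multiplicity \cite[\S4.3]{Ful} gives
$$e(J_0)=2^M+S(\nu)+S(\nu'),\qquad S(\nu)=\int_{\PP^{\nu-2}}\frac{(1+2\eta)^M}{(1+\eta)^{\nu'}(1-\eta)},$$
where $\eta$ is the hyperplane class. Substituting $\eta=z/(1-z)$ in the residue shows that $S(\nu)$ is the coefficient of $z^{\nu-2}$ in
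$$\frac{(1+z)^M}{(1-z)(1-2z)}=(1+z)^{M-1}\left(\frac{3}{1-2z}-\frac{2}{1-z}\right).$$
So $S(\nu)$ is the sum of $\binom{M-1}{j}(\varphi(j-\nu+1)-2)$ over $j\le\nu-2$. Replacing $j$ by $M-1-j$, we find that $S(\nu')$ is the same sum over $j\ge\nu$. Since $2^M=2\sum_j\binom{M-1}{j}$, it follows that
$$e(J)=3^g\sum_{j=0}^{4g-6}\binom{4g-6}{j}\varphi(j-\nu+1),$$
and putting $j=2g-3+l$ gives Theorem \ref{three}.

\begin{rmk} Which monomials of $a_3$ matter depends on the direction of approach to the component. The three cases $\epsilon=0$, $0<\epsilon<1$ and $\epsilon=1$ are all used, and this is why the answer is a sum and not a ratio of weights. In higher rank the multiplicities of the wobbly components on which $\phi$ is nowhere regular remain to be found.
\end{rmk}

\end{document}
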